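\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Cm}{\mathbb{C}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\Nm}{\mathbb{N}}
\newcommand{\Jm}{\mathbb{J}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\htop}{h_{\mathrm{top}}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{prop}[lem]{Proposition}

\def\proof{\noindent{\sc Proof. }}
\def\qed{\mbox{}\hfill{\small\fbox{}}\par\medskip}

\begin{document}

\begin{center}
{\huge\bf Counting periodic orbits of convex Hamiltonian systems.\par}
\vspace{.4cm}
-----
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

Let $H$ be a Hamiltonian on a cotangent bundle, convex in the fibers. Following Ma\~n\'e \cite{Ma}, one wants to describe the dynamics of $H+u$ when $u$ is a typical potential, that is, a typical function on the base. For a Riemannian Hamiltonian, this amounts to describing a typical metric in a conformal class. The first objects to understand are the periodic orbits. On a given regular energy level, they are all non-degenerate when $u$ is generic. This analogue of the bumpy metric theorem \cite{Ab,An} is the outcome of \cite{O,RR,AB,Be}. On a compact level, it implies that the number $N(T)$ of periodic orbits of period at most $T$ is finite, but it gives no bound on this number.

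In negative curvature, $N(T)$ grows exponentially, and its rate of growth is the topological entropy \cite{Mar}. Whether a typical system, hyperbolic or not, can have many more periodic orbits than its entropy accounts for is an old question. Artin and Mazur \cite{AM} proved that the growth is at most exponential for a dense set of maps, by an algebraic argument which does not apply to flows. Bowen \cite{Bo} asked whether the rate of growth is generically the entropy. The answer is negative: arbitrarily fast growth is locally generic among diffeomorphisms \cite{Ka}, and locally dense among analytic area-preserving maps \cite{As}. Arnold \cite[Problem 1994-47]{Ar} conjectured that exponential bounds are recovered if typical is understood in the sense of measure. This fails for some generic families of finite smoothness \cite{Bg}, and the known positive results are weaker than exponential. After Yomdin's quantitative Kupka-Smale theorem \cite{Y85}, Kaloshin and Hunt \cite{KH} obtained bounds of the form $\exp(n^{1+\epsilon})$ for prevalent maps. For geodesic flows, the best result we know is due to Canzani and Galkowski \cite{CG}: a predominant set of finitely smooth metrics satisfies a stretched exponential bound $N(T)\le \exp(CT^{a})$, with $a>1$. To our knowledge, an exponential bound was not available even for a dense set of metrics.

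We prove here the exponential bound, with the optimal exponent, in the real-analytic category. In every dimension, for almost every potential, $N(T)\le e^{(\htop+o(1))T}$. On surfaces, $\frac1T\log N(T)$ converges to $\htop$. In particular, these statements hold for almost every metric in each analytic conformal class. It follows that they hold for a dense set of smooth metrics, and that they hold along a sequence of times for a $C^\infty$ generic metric.

The main observation is that, for an analytic flow, an extremely weak form of non-degeneracy already gives the optimal count: it is enough that the orbits of period at most $T$ be non-degenerate by an amount $\exp(-e^{o(T)})$. This leaves enough room to prove a quantitative bumpy theorem using polynomial potentials. Several of the tools are borrowed. Counting with B\'ezout's theorem comes from \cite{AM}, and combining it with Taylor approximation comes from \cite{Y85,Y87}. Random power series, perturbations by interpolation polynomials and the reduction of close returns to shorter periods are used in \cite{KH}. The monotonicity argument in Proposition \ref{prop-proba} is a quantitative version of a classical one, see \cite{Bt}. Entropy was already known to control some restricted counts, namely those of sufficiently hyperbolic periodic points on surfaces \cite{Bur} and of long bars in the Morse barcode of a metric \cite{GGM}. A qualitative bumpy theorem in an analytic setting can be found in \cite{Cl}.

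\section{Introduction.}

Let $M$ be a closed real-analytic manifold of dimension $1+d$, with $d\ge1$. We fix an analytic embedding of $M$ into the ball of radius $1/2$ of some $\Rm^\nu$. We also fix weights $a_\alpha$, $\alpha\in\Nm^\nu$, such that
$$
r_1^{1+|\alpha|}\le a_\alpha\le a\,r_2^{|\alpha|}
$$
for some $r_1,r_2\in(0,1)$ and $a>0$. The random potential is
$$
u_\omega(x)=\sum_{\alpha}\omega_\alpha a_\alpha x^\alpha,\qquad x\in M,
$$
where the $\omega_\alpha$ are independent and uniformly distributed in $[-1,1]$. These potentials are uniformly bounded on a complex neighborhood of $M$, and they are as small as we wish when $a$ is small. The words \textit{almost every} refer to the law of $\omega$.

A Hamiltonian $H:T^*M\to\Rm$ is called \textit{Tonelli} if it is superlinear in $p$ and if $\partial^2_{pp}H$ is positive definite everywhere. We set
$$
e_0(H)=\max_{q}\min_{p}H(q,p).
$$
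If $e>e_0(H)$, then the level $\{H=e\}$ is compact, and the velocity $\partial_pH$ does not vanish on it. For the flow on such a level, $N(T)$ denotes the number of periodic orbits of minimal period at most $T$, and $\htop$ denotes the topological entropy of the time-one map. A \textit{closed orbit} $\theta$ is a periodic orbit together with one of its periods, not necessarily the minimal one. We denote by $P_\theta$ its linearized return map in the energy level.

\begin{thm}\label{thm-1}
Let $H$ be a real-analytic Tonelli Hamiltonian, and let $e\in\Rm$. For almost every $\omega$ such that $e>e_0(H+u_\omega)$, the flow of $H+u_\omega$ on the level $e$ has the following properties. There is a constant $C$ such that, for all large $T$ and each closed orbit $\theta$ of period at most $T$,
\begin{equation}\label{eq-nd}
|\det(P_\theta-I)|\ge\exp\big(-T^{C\log T}\big).
\end{equation}
The periodic orbits satisfy
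\begin{equation}\label{eq-count}
\limsup_{T\to\infty}\frac1T\log^+N(T)\le\htop .
\end{equation}
If $M$ is a surface, then
\begin{equation}\label{eq-lim}
\lim_{T\to\infty}\frac1T\log^+N(T)=\htop .
\end{equation}
\end{thm}

The law of $u_\omega$ does not depend on $H$, and any analytic potential can be added to $H$ beforehand. The conclusions are thus prevalent in the sense of \cite{HSY}. By Fubini's theorem, given a continuous family of such Hamiltonians depending on finitely many parameters, almost every translate of the family by $u_\omega$ satisfies them for Lebesgue almost every parameter. This is Arnold's conjecture in our setting, typical families being understood in the sense of prevalence. Only a neighborhood of the energy level plays a role in the proof, so analytic Finsler metrics, reversible or not, are also covered. The bound (\ref{eq-count}) is optimal in every dimension, since equality holds in negative curvature.

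For geodesic flows, we obtain the following statement, where $N(T)$ counts the oriented prime closed geodesics of length at most $T$.

\begin{thm}\label{thm-2}
Let $g$ be a real-analytic Riemannian metric on $M$. For almost every $\omega$ such that $1+u_\omega>0$, the geodesic flow of $(1+u_\omega)g$ satisfies (\ref{eq-nd}) and (\ref{eq-count}), as well as (\ref{eq-lim}) if $M$ is a surface.

In the space of smooth metrics on $M$, with the $C^\infty$ topology, these properties hold on a dense set. Moreover, there is a residual set on which
\begin{equation}\label{eq-liminf}
\liminf_{T\to\infty}\frac1T\log^+N(T)\le\htop,
\end{equation}
with equality if $M$ is a surface.
\end{thm}

Two restrictions should be kept in mind. We do not prove that (\ref{eq-count}) is prevalent when $H$ is only smooth, because the estimate (\ref{eq-nd}) is too weak for that. We also say nothing about the levels $e\le e_0$, where an orbit may go back and forth along the same arc of $M$.

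\section{Proof of the Non-degeneracy Estimate.}\label{sec-nd}

We take $e=0$ and write $E_\omega=\{H+u_\omega=0\}$. The set of those $\omega$ for which $e_0(H+u_\omega)<0$ is open in the product topology. Each of its points has arbitrarily small neighborhoods which are products of closed intervals, all but finitely many being equal to $[-1,1]$. On such a box, $u_\omega$ is the sum of a fixed analytic function, which we add to $H$, and of a random series of the same type with other weights. It is enough to treat countably many boxes. We can therefore assume that $e_0(H+u_\omega)<0$ for all $\omega$, and that all the Hamiltonians $H+u_\omega$ are as close as we need to one of them.

The letters $c$ and $C$ denote positive constants which depend only on $M$, $H$ and the weights, and which may change from line to line. The integer $T$ is always assumed large enough in terms of these data.

We denote by $Q(t)\in M\subset\Rm^\nu$ the projection of an orbit of $E_\omega$. These curves extend holomorphically, with uniform bounds, to a strip of uniform width around the real axis, and their speed is bounded from below. Multiplying the Hamiltonians by a small constant, which does not affect (\ref{eq-nd}), we can assume that
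\begin{equation}\label{eq-lip}
c|t-t'|\le|Q(t)-Q(t')|\le C|t-t'|\qquad\text{when }|t-t'|\le10 .
\end{equation}

A \textit{section} is given by a chart $q=(q_0,q_*)\in\Rm\times\Rm^d$ and a small closed ball $B\subset\Rm^{2d}$. It consists of points of $E_\omega$ such that $q_0=0$, $\partial_{p_0}H>0$ and $z=(q_*,p_*)\in2B$, where $2B$ is the concentric ball of double radius. The coordinate $p_0$ is determined by the energy, so $z$ is a system of symplectic coordinates which does not depend on $\omega$. The \textit{core} of the section is the part where $z\in B$. By compactness, we can fix finitely many sections in such a way that each orbit segment of duration $1$ meets a core. In view of (\ref{eq-lip}), we can take them so small that two passages of an orbit through the same section are more than $10$ apart in time.

A \textit{return} is an orbit segment which starts at time $0$ from a point $z$ of a core, and ends at a time $s\in[9,T+1]$ in the same section, close to $z$. It determines a symplectic return map $P$ near $z$. By the Gronwall lemma, this map remains defined when $z$ and the potential are changed by less than $e^{-CT}$, the potential being measured in $C^5$ norm. Its derivatives of order at most three with respect to $z$ and to the potential are bounded by $e^{CT}$.

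Given a function $\psi$ on $M$, we set
$$
\Gamma_\psi(z)=\int_0^{s(z)}\psi(Q(t,z))\,dt ,
$$
where $Q(t,z)$ is the projected orbit of $z$ and $s(z)$ is its return time. When $\lambda\psi$ is added to the Hamiltonian, the derivative of $P$ with respect to $\lambda$ is
\begin{equation}\label{eq-var}
\partial_\psi P(z)=dP(z)\,\Jm\,\nabla\Gamma_\psi(z),
\end{equation}
where $\Jm$ is the standard symplectic matrix. Let us recall why. Pull back $dp\wedge dq$ by the family of zero energy orbits parametrized by $(t,z,\lambda)$. The contraction of this closed form with $\partial_t$ is $\psi(Q)\,d\lambda$. Integrating along the orbits, we get $P^*(dp_*\wedge dq_*)-dp_*\wedge dq_*=d\Gamma_\psi\wedge d\lambda$ in the variables $(z,\lambda)$. Contracting with $\partial_\lambda$ gives (\ref{eq-var}).

We say that a return is \textit{$\delta$-solitary} if there is a time $t_0\in[2,3]$ such that
$$
|Q(t)-Q(t_0)|\ge\delta\qquad\text{for all }t\in[t_0+1,s+1/2].
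$$
If bump functions were allowed, we would perturb such a return by a potential supported in the $\delta$-ball around $Q(t_0)$. Approximating this bump by a polynomial would require a degree of order at least $1/\delta$. The next lemma will be used with a degree of order $T\log(1/\delta)$ only.

\begin{lem}\label{lem-poly}
Let $\delta\le e^{-T}$, and let $D$ be an integer such that $T\le D\le1/\delta$. Given a $\delta$-solitary return starting from $z$, there are a symmetric matrix $S$ and polynomials $\psi_0,\dots,\psi_{2d}$ on $\Rm^\nu$ with the following properties.

We have $\delta^{CT}I\le S\le\delta^{-CT}I$. The $\psi_i$ have degree at most $CD$, coefficients bounded by $C^D$, and $\|\psi_i\|_{C^5(M)}\le\delta^{-CT}$. Finally, $(b_i)$ being the standard basis of $\Rm^{2d}$,
$$
|\nabla\Gamma_{\psi_0}(z)|+|\nabla^2\Gamma_{\psi_0}(z)-S|+\sum_{i=1}^{2d}|\nabla\Gamma_{\psi_i}(z)-Sb_i|\le\delta^{-CT}2^{-D}.
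$$
\end{lem}

\proof
We set $x_0=Q(t_0)$, and we extend the scalar product bilinearly to $\Cm^\nu$. There are constants $\ell\in(0,1/4)$ and $\rho>0$ such that the following holds for each time $t_i$. The function $t\mapsto\langle Q(t),Q'(t_i)\rangle$ is univalent, with derivative bounded away from zero, on the complex disc of center $t_i$ and radius $2\ell$. For each $x$ in the complex ball of center $Q(t_i)$ and radius $2\rho$, the equation $\langle x-Q(t),Q'(t_i)\rangle=0$ has a solution $t=\tau_i(x)$ with $|\tau_i(x)-t_i|\le\ell$. The map
$$
n_i(x)=x-Q(\tau_i(x))
$$
is then holomorphic and bounded on this ball, and real at real points. It vanishes at the points $Q(t)$ of the ball with $|t-t_i|\le\ell$.

Let $U$ be the closed real ball of center $x_0$ and radius $\rho/4$. Decreasing $\rho$, we can assume by (\ref{eq-lip}) that the times $t\in[0,t_0+2]$ such that $Q(t)\in U$ satisfy $|t-t_0|\le\ell$. Among the times $t\in[t_0+2,s]$ such that $Q(t)\in U$, we choose a maximal $\ell$-separated family $t_1,\dots,t_l$. We have $l\le CT$. The function
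$$
G=\prod_{i=1}^l\langle n_i,n_i\rangle^2
$$
is holomorphic and bounded by $C^T$ on the complex ball of center $x_0$ and radius $\rho$, and it is non-negative at real points. It vanishes to order four at each point $Q(t)\in U$ with $t\in[t_0+2,s]$. Since the return is solitary, $|n_i(x_0)|\ge\delta$ for $i\ge1$, hence
\begin{equation}\label{eq-G}
G(Q(t))\ge\delta^{CT}\qquad\text{when }|t-t_0|\le\delta^2 .
\end{equation}

For $v\in\Rm^{2d}$, let $J_v(t)=\partial_zQ(t,z)\cdot v$, and let
$$
Y_v(t)=J_v(t)-\frac{\langle J_v(t),Q'(t_0)\rangle}{\langle Q'(t),Q'(t_0)\rangle}\,Q'(t).
$$
This is $dn_0(Q(t))\cdot J_v(t)$. If $\ell$ is small enough, $Y_v$ is holomorphic and bounded by $C|v|$ for $|t-t_0|\le2\ell$. We claim that $|Y_v(t_0)|+|Y_v'(t_0)|\ge c|v|$. By compactness, it is enough to check that this sum is not zero when $v\ne0$. If it is zero, then we can subtract a multiple of the Hamiltonian vector field from our variation, and obtain a solution of the linearized equation whose projection $J$ satisfies $J(t_0)=0$ and $J'(t_0)\in\Rm Q'(t_0)$. At time $t_0$, this solution is a vertical vector $\pi$ tangent to the level. So $\pi\cdot Q'(t_0)=0$, while $J'(t_0)=\partial^2_{pp}H\cdot\pi$. We get $\partial^2_{pp}H(\pi,\pi)=0$, hence $\pi=0$ by convexity. The initial variation was therefore tangent both to the flow and to the section, and $v=0$. The claim and Taylor's formula give
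\begin{equation}\label{eq-Y}
\int_{|t-t_0|\le\delta^2}|Y_v(t)|^2dt\ge c\,\delta^6|v|^2 .
\end{equation}

We now consider the holomorphic functions
$$
f_0=\tfrac12G\,\langle n_0,n_0\rangle,\qquad f_i=G\,\langle n_0,Y_{b_i}\circ\tau_0\rangle\quad(1\le i\le2d),
$$
their Taylor polynomials $f_i^D$ of degree $D$ at $x_0$, and the polynomials
$$
\psi_i=\chi f_i^D,\qquad\chi(x)=\big(1-\langle x-x_0,x-x_0\rangle\big)^{KD}.
$$
Note that $0\le\chi\le1$ on $M$. By the Cauchy estimates, $\|f_i-f_i^D\|_{C^5(U)}\le C^T2^{-D}$, and $f_i^D$ is bounded by $C^D$ on the unit polydisc. We fix the integer $K$, independently of $T$, $\delta$ and $D$, so large that $(1-\rho^2/64)^{K}$ compensates this last growth with a factor $1/2$ to spare. Let $\beta$ be a standard cutoff function, supported in $U$ and equal to $1$ on the ball of center $x_0$ and radius $\rho/8$. Estimating separately inside and outside this ball, we get
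\begin{equation}\label{eq-approx}
\|\psi_i-\beta\chi f_i\|_{C^5(M)}\le C^TD^52^{-D},\qquad\|\beta\chi f_i\|_{C^5(M)}\le C^TD^5 .
\end{equation}
The polynomials $\psi_i$ are bounded by $C^D$ on the unit polydisc, hence so are their coefficients.

Define
$$
S(v,w)=\int_{|t-t_0|\le\ell}(\beta\chi G)(Q(t))\,\langle Y_v(t),Y_w(t)\rangle\,dt .
$$
Since $D\le1/\delta$, we have $\beta\chi\ge1/2$ at $Q(t)$ when $|t-t_0|\le\delta^2$. The bounds on $S$ then follow from (\ref{eq-G}) and (\ref{eq-Y}).

The functions $\tilde f_i=\beta\chi f_i$ vanish along the whole return. Their derivatives of order one and two also vanish at $Q(t)$ for the times $t\in[0,s]$ such that $|t-t_0|>\ell$. For the other times, we have
$$
d\tilde f_i\cdot J_w=\beta\chi G\,\langle Y_{b_i},Y_w\rangle\quad(i\ge1),\qquad d\tilde f_0=0,\qquad d^2\tilde f_0(J_v,J_w)=\beta\chi G\,\langle Y_v,Y_w\rangle .
$$
Therefore $\nabla\Gamma_{\tilde f_i}(z)=Sb_i$, $\nabla\Gamma_{\tilde f_0}(z)=0$ and $\nabla^2\Gamma_{\tilde f_0}(z)=S$. We conclude with (\ref{eq-approx}), because the first two derivatives of $\Gamma_\psi$ are bounded by $e^{CT}\|\psi\|_{C^2}$.
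\qed

We say that $\omega$ is \textit{$(T,\delta,\epsilon)$-bad} if $E_\omega$ contains a $\delta$-solitary return such that
$$
|P(z)-z|\le\epsilon,\qquad|dP(z)v-\zeta v|\le\epsilon
$$
for some unit vector $v\in\Cm^{2d}$ and some root of unity $\zeta$ of order at most $T$. These conditions define a compact set of parameters $\omega$.

\begin{prop}\label{prop-proba}
There is a constant $K_0$ such that, for $0<\epsilon\le\delta\le e^{-T}$, the probability of being $(T,\delta,\epsilon)$-bad is at most $\epsilon\,\delta^{-K_0T}$.
\end{prop}

\proof
We set $\Lambda=\delta^{-C_1T}$, where $C_1$ is a large constant, and $D=\lceil20\log_2\Lambda\rceil$. We have $T\le D\le1/\delta$. Since the constants of Lemma \ref{lem-poly} do not depend on $D$, we can choose $C_1$ in such a way that $\Lambda$ dominates each of the finitely many quantities of the form $\delta^{-CT}$ which appear below. We can assume that $\epsilon\le1/\Lambda$, otherwise there is nothing to prove. The constants implied by the symbol $O$ depend only on $d$.

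We cover each core by $C\epsilon^{-2d}$ closed cells of diameter at most $\epsilon$. We fix a section, a cell containing $z$, an integer $k$ such that $|s-k|\le1$, and the root $\zeta$. There are at most $CT^3\epsilon^{-2d}$ such choices. Let $F$ be the compact set of those $\omega$ which are bad with the chosen data. It is enough to prove that $F$ has probability at most $\Lambda^C\epsilon^{2d+1}$.

Let $n\le C^D$ be the number of monomials allowed by the degree bound of Lemma \ref{lem-poly}. We freeze all the other coefficients $\omega_\alpha$, and we cut $[-1,1]^n$ into cubes of side $2^{-D}$. Let $\mathcal C$ be a cube which meets $F$. We choose $\omega^*\in F\cap\mathcal C$ and a corresponding return, starting from $z^*$. Lemma \ref{lem-poly} provides $S$ and $\psi_0,\dots,\psi_{2d}$, and we set $A=dP_{\omega^*}(z^*)$. The norms of $A^{\pm1}$ and $S^{\pm1}$ are at most $\Lambda$.

For $\omega\in\mathcal C$, we have $\|u_\omega-u_{\omega^*}\|_{C^5}\le C2^{-D}$, so the return map $P_\omega$ is defined near $z^*$. Write $\psi_y=\sum_{i\ge1}y_i\psi_i$ for $y\in\Rm^{2d}$. By (\ref{eq-var}), its derivative in $z$, and Lemma \ref{lem-poly}, the following estimates hold at the point $z^*$, for all $\omega\in\mathcal C$:
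\begin{equation}\label{eq-der}
\begin{aligned}
\partial_{\psi_0}P&=O(\Lambda^{-19}),&\qquad\partial_{\psi_y}P&=A\Jm Sy+O(\Lambda^{-19}|y|),\\
\partial_{\psi_0}dP&=A\Jm S+O(\Lambda^{-19}),&\partial_{\psi_y}dP&=O(\Lambda|y|),
\end{aligned}
\end{equation}
and $dP=A+O(\Lambda^{-19})$. If moreover $\omega\in F$, then its bad return starts within $\epsilon$ of $z^*$, and it is described by the same map $P_\omega$ because $k$ is fixed. Hence
\begin{equation}\label{eq-bad}
|P_\omega(z^*)-z^*|\le\Lambda\epsilon,\qquad|dP_\omega(z^*)v-\zeta v|\le\Lambda\epsilon
\end{equation}
for some unit vector $v$.

Let $w_i\in\Rm^n$ be the vector of coefficients of $\psi_i$ in the basis $(a_\alpha x^\alpha)$. For $\omega'\in\Rm^n$, we consider the slice
$$
F_{\omega'}=\Big\{(\lambda,y)\in\Rm\times\Rm^{2d}:\ \omega'+\lambda w_0+\sum_{i\ge1}y_iw_i\in F\cap\mathcal C\Big\}.
$$
Take two points of this slice, and let $(\lambda,y)$ be their difference. Denote by $A_1,A_2$ the corresponding matrices $dP(z^*)$, and by $v_1,v_2$ the corresponding unit vectors in (\ref{eq-bad}). The first line of (\ref{eq-der}), integrated along a segment of $\mathcal C$, and the first inequality of (\ref{eq-bad}) give
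\begin{equation}\label{eq-y}
|y|=O(\Lambda^3\epsilon+\Lambda^{-17}|\lambda|).
\end{equation}
The second line of (\ref{eq-der}) then gives
$$
A_1^{-1}A_2=I+\lambda\Jm S+O(\Lambda^5\epsilon+\Lambda^{-15}|\lambda|).
$$
Real symplectic matrices preserve the sesquilinear form $\Omega(v,w)=\bar v^t\Jm^tw$. On the one hand,
$$
\Omega(A_1v_1,A_2v_2)=\Omega(v_1,A_1^{-1}A_2v_2)=\Omega(v_1,v_2)+\lambda\,\bar v_1^tSv_2+O(\Lambda^5\epsilon+\Lambda^{-15}|\lambda|).
$$
On the other hand, since $|\zeta|=1$, (\ref{eq-bad}) shows that this number is $\Omega(v_1,v_2)+O(\Lambda\epsilon)$. Consequently,
$$
|\lambda|\ge\Lambda^7\epsilon\quad\Longrightarrow\quad\bar v_1^tSv_2=O(\Lambda^{-2}).
$$
But $\bar v^tSv\ge\Lambda^{-1}$ for each unit vector $v$. If the slice contained $2d+1$ points whose first coordinates are $\Lambda^7\epsilon$-separated, we would thus get $2d+1$ vectors of $\Cm^{2d}$ with an invertible Gram matrix, which is impossible. So the projection of the slice on the first coordinate is covered by $2d$ intervals of length $2\Lambda^7\epsilon$. By (\ref{eq-y}), the fibers of this projection have diameter $O(\Lambda^3\epsilon)$. We obtain
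$$
\operatorname{vol}F_{\omega'}\le C\Lambda^{7+6d}\epsilon^{2d+1}.
$$

Finally, we average over the slices. The lower bound on the weights gives $\|w_i\|_\infty\le C^D$. So there is a number $b\ge\Lambda^{-C}$ such that $\|\lambda w_0+\sum y_iw_i\|_\infty\le2^{-D}/n$ for all $(\lambda,y)\in[-b,b]^{2d+1}$. By Fubini's theorem,
$$
(2b)^{2d+1}\operatorname{vol}(F\cap\mathcal C)=\int_{\Rm^n}\operatorname{vol}\big(F_{\omega'}\cap[-b,b]^{2d+1}\big)\,d\omega' .
$$
The integrand vanishes outside of a cube of volume $(1+2/n)^n\operatorname{vol}\mathcal C\le8\operatorname{vol}\mathcal C$. The proportion of $F$ in $\mathcal C$ is therefore at most $\Lambda^C\epsilon^{2d+1}$. It remains to sum over the cubes and to integrate over the frozen coefficients.
\qed

A periodic orbit need not be solitary, since it may stay very close to a multiple of a shorter, almost closed, segment. We now show that this is the only obstruction. We use the scales
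$$
\delta_j=\exp(-T^{2+3j}),\qquad0\le j\le J+1,\qquad J=\lceil\log_2T\rceil .
$$
They satisfy $\delta_{j+1}=\delta_j^{T^3}$, and the factors $e^{CT}$ are negligible compared to any fixed power of them.

Consider a periodic orbit of $E_\omega$, of minimal period $L\le T$, and set
$$
\xi(t)=\big(Q(t),Q'(t)/|Q'(t)|\big),\qquad\Delta(s)=\max_t|\xi(t+s)-\xi(t)| .
$$
The function $\Delta$ is even, subadditive and $L$-periodic. It satisfies $\Delta(s)\le C|s|$, and $\Delta(s)\ge c|s|$ for $|s|\le10$. By convexity, the map which associates to a point of $E_\omega$ its position and the direction of its velocity is a diffeomorphism onto the unit tangent bundle of $M$, with uniform bounds. The Gronwall lemma thus gives
\begin{equation}\label{eq-gron}
\Delta(s)\le e^{CT}|\xi(t+s)-\xi(t)|\qquad\text{for all }s,t.
\end{equation}

\begin{lem}\label{lem-root}
There are integers $j\in[0,J]$ and $m\ge1$ such that $\sigma=L/m$ satisfies
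$$
\sigma\ge10,\qquad\Delta(\sigma)\le\delta_{j+1}^{1/2},\qquad\Delta(s)\ge\delta_j\ \text{ whenever }\dist(s,\sigma\Zm)\ge1/2 .
$$
\end{lem}

\proof
The first two inequalities hold for $(j,m)=(J,1)$. Assume that they hold for a pair $(j,m)$, and that the third one fails for some $s$. By the Dirichlet principle, there are integers $k\in[1,T]$ and $l$ such that $|ks-lL|\le1$. Since $\Delta(ks-lL)\le k\delta_j$, the number $s'=lL/k$ satisfies $|s-s'|\le C\delta_j$. So $\Delta(s')\le C\delta_j$, and $s'\notin\sigma\Zm$.

The subgroup of $\Rm/L\Zm$ generated by $\sigma$ and $s'$ is cyclic, of order $m'$ with $2m\le m'\le mk\le T^2$. On this subgroup, we have
$$
\Delta\le m\Delta(\sigma)+k\Delta(s')\le\delta_j^{1/2}.
$$
Its generator $L/m'$ is at least $10/T^2$. It cannot be smaller than $10$, because we would then have $\Delta(L/m')\ge c/T^2$. So the first two inequalities hold for $(j-1,m')$.

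Each step at least doubles $m$, and $m\le T/10$. The process therefore stops after at most $J$ steps.
\qed

\begin{lem}\label{lem-sol}
With $j$ and $\sigma$ as in Lemma \ref{lem-root}, there is a time $t_0$ such that $|Q(t)-Q(t_0)|\ge\delta_j^{12}$ whenever $\dist(t-t_0,\sigma\Zm)\ge1$.
\end{lem}

\proof
We write $\delta=\delta_j$ and $R(q,v)=(q,-v)$. Suppose that the conclusion is false. Each time $t$ then has a partner $t'$, such that $|Q(t')-Q(t)|<\delta^{12}$ and $\dist(t'-t,\sigma\Zm)\ge1$.

Fix $t$, and consider the times $t_i=t+i\delta^6$, $0\le i\le T$. Two of their partners, suitably chosen modulo $L$, satisfy $|t_i'-t_k'|\le1$. By (\ref{eq-lip}), we actually have $|t_i'-t_k'|\le CT\delta^6$. The chords $Q(t_i)-Q(t_k)$ and $Q(t_i')-Q(t_k')$ differ by at most $2\delta^{12}$, and the first one has length at least $c\delta^6$. Comparing these chords with the tangents, we see that $\xi(t_i')$ is within $CT\delta^6\le\delta^5$ of either $\xi(t)$ or $R\xi(t)$. The first case is excluded by (\ref{eq-gron}) and Lemma \ref{lem-root}. So, for each $t$, the point $R\xi(t)$ is within $\delta^5$ of the curve $\xi$.

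Set $h=\delta^2$, and choose for each $k\ge0$ a time $s_k$ such that $|\xi(s_k)-R\xi(kh)|\le\delta^5$. We have $|\xi(s_{k+1})-\xi(s_k)|\le Ch$, hence $\Delta(s_{k+1}-s_k)<\delta$, and $s_{k+1}-s_k$ is within $1/2$ of $\sigma\Zm$. Adding any multiple of $\sigma$ to $s_k$ moves $\xi(s_k)$ by at most $m\Delta(\sigma)\le\delta^5$. We can thus assume that, for all $k$,
$$
|s_{k+1}-s_k|\le1/2,\qquad|\xi(s_k)-R\xi(kh)|\le2\delta^5 .
$$
Then $|s_{k+1}-s_k|\le Ch$ by (\ref{eq-lip}), and
$$
(s_{k+1}-s_k)\,Q'(s_k)=h\,Q'(kh)+O(h^2).
$$
The two velocities point in nearly opposite directions, so $s_{k+1}<s_k$. The sequence $s_k-kh$ thus decreases by steps of size between $h$ and $Ch$, and one of its terms is within $Ch$ of $L\Zm$. For this index, $|\xi(kh)-R\xi(kh)|\le Ch$. This is absurd, since the left hand side is equal to $2$.
\qed

\noindent
\textsc{proof of (\ref{eq-nd}).}
We set $\epsilon_j=\delta_j^{T^2}$. By Proposition \ref{prop-proba}, the probability that $\omega$ is $(T,\delta_j^{12},\epsilon_j)$-bad for some $j\in[0,J]$ is at most $e^{-T}$. By the Borel-Cantelli lemma, for almost every $\omega$, this happens for only finitely many integers $T$. We fix such an $\omega$ and a larger $T$.

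Let $\theta$ be a closed orbit of period at most $T$. We apply Lemmas \ref{lem-root} and \ref{lem-sol} to the underlying periodic orbit, and we write $\eta=\delta_{j+1}^{1/2}$. The period of $\theta$ is $k\sigma$ for some integer $k\le T$. We choose the origin of time in such a way that the orbit is in a core at time $0$, at a point $z_0$, and that $t_0\in[2,3]$. For each $i\le k$, the orbit crosses the same section at a time within $CT\eta$ of $i\sigma$, at a point $z_i$ such that $|z_i-z_0|\le CT\eta$. We have $z_k=z_0$.

The segment from $z_0$ to $z_1$ is a $\delta_j^{12}$-solitary return. Its return map $P$ satisfies $P(z_i)=z_{i+1}$, and $|P(z_0)-z_0|\le\epsilon_j$. Since $\omega$ is not bad, the matrix $A=dP(z_0)$ satisfies $\|(A-\zeta)^{-1}\|\le1/\epsilon_j$ for each $k$-th root of unity $\zeta$. The identity
$$
(A^k-I)^{-1}=\frac1k\sum_{\zeta^k=1}\zeta\,(A-\zeta)^{-1}
$$
gives $\|(A^k-I)^{-1}\|\le1/\epsilon_j$. Now $P_\theta=dP(z_{k-1})\cdots dP(z_0)$, and the first two derivatives of $P$ are bounded by $e^{C\sigma}$. Hence
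$$
\|P_\theta-A^k\|\le e^{CT}\eta\le\epsilon_j/2 .
$$
We conclude that $|\det(P_\theta-I)|\ge(\epsilon_j/2)^{2d}\ge\exp(-T^{3J+5})$.
\qed

\section{Proof of the Entropy Bound.}

We use the following result of Yomdin and Gromov \cite{Y87,Gr}, in the form in which it serves in \cite{Buz} to bound the local entropy of smooth maps.

\medskip\noindent
\textit{Let $f$ be a $C^\infty$ diffeomorphism of a closed Riemannian manifold $Z$ of dimension $n$, and let $\kappa>0$. There are $\rho>0$ and $C$ such that, for all $x\in Z$ and $k\ge1$, the set $\{y:\dist(f^iy,f^ix)\le\rho\text{ for }0\le i\le k\}$ is covered by the images of at most $Ce^{\kappa k}$ maps $\phi:[0,1]^n\to Z$ such that all the maps $f^i\circ\phi$, $0\le i\le k$, are $1$-Lipschitz.}
\medskip

By the definition of entropy, $Z$ is covered by at most $Ce^{(\htop+\kappa)k}$ such dynamical balls. Subdividing the cubes $[0,1]^n$, we deduce that, for all $k\ge1$ and all $r\in(0,1)$, the manifold $Z$ is covered by at most
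\begin{equation}\label{eq-cover}
C_\kappa\,r^{-n}e^{(\htop+2\kappa)k}
\end{equation}
sets whose images under $f^i$, $0\le i\le k$, have diameter at most $r$. What matters here is that $C_\kappa$ does not depend on $r$.

\begin{prop}\label{prop-count}
Let $\varphi^t$ be a real-analytic flow without fixed points on a closed manifold $Z$. Assume that, for all large $T$, the periodic orbits of minimal period at most $T$ satisfy $|\det(P_\theta-I)|\ge\gamma(T)$, where $0<\gamma(T)\le1/3$ and $\log\log(1/\gamma(T))=o(T)$. Then (\ref{eq-count}) holds.
\end{prop}

\proof
Let $n=\dim Z$. We fix $\kappa>0$ and an integer $K\ge2$, and we let the integer $T$ go to infinity. The constants $C$ may now depend on $\kappa$ and $K$.

Using a finite analytic atlas, we choose through each point of $Z$ a local transversal to the flow, namely a piece of the hyperplane orthogonal to the vector field in one of the charts. We identify it with a ball of $\Rm^{n-1}$ centered at $0$. The vector field extends holomorphically to a complex neighborhood of $Z$. By the Gronwall lemma and the implicit function theorem, there is a constant $C_0$, independent of $K$ and $\kappa$, with the following property. Set
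$$
r=e^{-C_0T/K}.
$$
For each $x\in Z$ and each $t\in[0,T/K]$, the transition map from the transversal at $x$ to the transversal at $\varphi^t(x)$ is holomorphic and bounded by $1$ on the complex ball of radius $2r$.

We choose a point on each periodic orbit of minimal period at most $T$. We sort these orbits into classes, in such a way that two orbits of the same class have minimal periods which differ by at most $c\,r$, and have marked points which remain at distance at most $c\,r$ during the time interval $[0,T]$. Here $c$ is a small constant. By (\ref{eq-cover}), this can be done with at most
$$
CT\,r^{-n-1}e^{(\htop+2\kappa)T}
$$
classes. We shall prove that each class contains $e^{o(T)}$ orbits.

Fix a class, and one of its orbits, with marked point $x$ and minimal period $L$. Let $f_i$, $i\in\Zm/K\Zm$, be the transition map from the transversal at $\varphi^{iL/K}(x)$ to the next one. If $c$ is small enough, each orbit $\theta$ of the class crosses these transversals at points $y_i$, with $|y_i|\le r/2$, which form a zero of the map
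$$
F(y_0,\dots,y_{K-1})=\big(f_i(y_i)-y_{i+1}\big)_{i\in\Zm/K\Zm}.
$$
Distinct orbits give distinct zeros, and at such a zero we have
$$
|\det dF|=|\det(P_\theta-I)|\ge\gamma(T).
$$
Set $B=e^{CT}/\gamma(T)$, with $C$ large. By Cramer's rule, $\|dF^{-1}\|\le B$ at these zeros. By the Cauchy estimates, $\|d^2F\|\le B$ on the domain where all $|y_i|\le3r/4$, and this domain contains the balls of radius $1/(4B^2)$ centered at these zeros.

On each of these balls, $dF$ is within $1/(4B)$ of its value at the center. So $F$ is injective on them, and our zeros are at least $1/(4B^2)$ apart. For the same reason, by the contraction principle, each map $\tilde F$ which is $B^{-4}$-close to $F$ in $C^1$ norm on the domain has a non-degenerate zero within $2B^{-3}$ of each of our zeros. These new zeros are distinct.

We take for $\tilde F$ the map obtained by replacing each $f_i$ by its Taylor polynomial of degree $D$. The $C^1$ error is at most $C2^{-D}/r$, which is less than $B^{-4}$ for some
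$$
D\le C\big(T+\log(1/\gamma(T))\big)=e^{o(T)}.
$$
By B\'ezout's theorem, $\tilde F$ has at most $D^{K(n-1)}=e^{o(T)}$ non-degenerate zeros. This bounds the number of orbits in the class, and we obtain
$$
\limsup_{T\to\infty}\frac1T\log^+N(T)\le\htop+2\kappa+\frac{(n+1)C_0}{K}.
$$
The result follows since $\kappa$ and $K$ are arbitrary.
\qed

\noindent
\textsc{proof of (\ref{eq-count}).}
The flow on the energy level is analytic and has no fixed point. By (\ref{eq-nd}), Proposition \ref{prop-count} applies with $\log\log(1/\gamma(T))=C(\log T)^2$.
\qed

\noindent
\textsc{proof of (\ref{eq-lim}).}
If $\htop=0$, this is (\ref{eq-count}). Otherwise, we use the following theorem of Lima and Sarig \cite{LS}, which refines a result of Katok \cite{Kat}: a $C^\infty$ flow without fixed points on a closed three-manifold, with $\htop>0$, satisfies $N(T)\ge c\,e^{\htop T}/T$ for some $c>0$ and all large $T$.
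\qed

\section{The Riemannian case}

We finish with the proof of Theorem \ref{thm-2}. Let $H(q,p)=|p|_g^2$. The potentials $u_\omega$ and $-u_\omega$ have the same law, and the condition $e_0(H-u_\omega)<1$ means that $1+u_\omega>0$. The level $\{H-u_\omega=1\}$ is the unit cotangent bundle of the metric $(1+u_\omega)g$. On this hypersurface, the flow of $H-u_\omega$ and the geodesic flow have the same orbits and the same return maps, and their periods agree up to a bounded factor. So the geodesic flow inherits (\ref{eq-nd}). The time change modifies both sides of (\ref{eq-count}), but we can apply Proposition \ref{prop-count} and \cite{LS} directly to the geodesic flow. This gives (\ref{eq-count}), and (\ref{eq-lim}) on surfaces.

Analytic metrics are dense among smooth metrics, and the weights can be multiplied by an arbitrarily small constant. The metrics just obtained thus form a dense set $\mathcal D$ in the $C^\infty$ topology.

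Let us finally prove (\ref{eq-liminf}). The topological entropy is upper semi-continuous in the $C^\infty$ topology \cite{Y87,N}. So, for each rational $a>0$, the set $W_a$ of metrics such that $\htop<a$ is open. For each integer $m$, let $U_{a,m}$ be the interior of the set of metrics such that $N(T)\le e^{aT}$ for some $T\ge m$.

If $g\in\mathcal D\cap W_a$, then $N_g(T)\le e^{aT}$ for some $T\ge m$. The closed geodesics of $g$ are non-degenerate, including the iterated ones. Consequently, for a metric $g'$ close enough to $g$, each prime closed geodesic of length at most $T$ is the continuation of one of those of $g$, and $N_{g'}(T)\le N_g(T)$. We have proved that $\mathcal D\cap W_a\subset U_{a,m}$. The countably many sets $W_a\setminus U_{a,m}$ are therefore nowhere dense, and (\ref{eq-liminf}) holds outside of their union. On a surface, the opposite inequality holds for every smooth metric by \cite{LS}.
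\qed

\begin{thebibliography}{99}
\small

\bibitem{Ab} R. Abraham, Bumpy metrics, \textit{Proc. Sympos. Pure Math.} 14 (1970), 1--3.

\bibitem{An} D. V. Anosov, On generic properties of closed geodesics, \textit{Math. USSR Izv.} 21 (1983), 1--29.

\bibitem{Ar} V. I. Arnold, \textit{Arnold's Problems}, Springer, 2004.

\bibitem{AM} M. Artin, B. Mazur, On periodic points, \textit{Ann. of Math.} 81 (1965), 82--99.

\bibitem{As} M. Asaoka, Abundance of fast growth of the number of periodic points in 2-dimensional area-preserving dynamics, \textit{Comm. Math. Phys.} 356 (2017), 1--17.

\bibitem{AB} S. Aslani, P. Bernard, Normal form near orbit segments of convex Hamiltonian systems, arXiv:2004.11102.

\bibitem{Bg} P. Berger, Generic family displaying robustly a fast growth of the number of periodic points, \textit{Acta Math.} 227 (2021), 205--262.

\bibitem{Be} P. Bernard, Non-degeneracy of closed orbits for generic potentials, \textit{J. \'Ec. polytech. Math.} 11 (2024).

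\bibitem{Bt} R. Bott, On the iteration of closed geodesics and the Sturm intersection theory, \textit{Comm. Pure Appl. Math.} 9 (1956), 171--206.

\bibitem{Bo} R. Bowen, \textit{On Axiom A diffeomorphisms}, CBMS Regional Conference Series 35, Amer. Math. Soc., 1978.

\bibitem{Bur} D. Burguet, Periodic expansiveness of smooth surface diffeomorphisms and applications, \textit{J. Eur. Math. Soc.} 22 (2020), 413--454.

\bibitem{Buz} J. Buzzi, Intrinsic ergodicity of smooth interval maps, \textit{Israel J. Math.} 100 (1997), 125--161.

\bibitem{CG} Y. Canzani, J. Galkowski, Logarithmic improvements in the Weyl law and exponential bounds on the number of closed geodesics are predominant, arXiv:2204.11921.

\bibitem{Cl} A. Clarke, Generic properties of geodesic flows on analytic hypersurfaces of Euclidean space, arXiv:1908.04662.

\bibitem{GGM} V. L. Ginzburg, B. Z. G\"urel, M. Mazzucchelli, Barcode entropy of geodesic flows, arXiv:2212.00943.

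\bibitem{Gr} M. Gromov, Entropy, homology and semialgebraic geometry, \textit{Ast\'erisque} 145--146 (1987), 225--240.

\bibitem{HSY} B. R. Hunt, T. Sauer, J. A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \textit{Bull. Amer. Math. Soc.} 27 (1992), 217--238.

\bibitem{Ka} V. Kaloshin, Generic diffeomorphisms with superexponential growth of number of periodic orbits, \textit{Comm. Math. Phys.} 211 (2000), 253--271.

\bibitem{KH} V. Kaloshin, B. R. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \textit{Ann. of Math.} 165 (2007), 89--170.

\bibitem{Kat} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \textit{Publ. Math. IH\'ES} 51 (1980), 137--173.

\bibitem{LS} Y. Lima, O. Sarig, Symbolic dynamics for three-dimensional flows with positive topological entropy, \textit{J. Eur. Math. Soc.} 21 (2019), 199--256.

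\bibitem{Ma} R. Ma\~n\'e, Generic properties and problems of minimizing measures of Lagrangian systems, \textit{Nonlinearity} 9 (1996), 273--310.

\bibitem{Mar} G. A. Margulis, Applications of ergodic theory to the investigation of manifolds of negative curvature, \textit{Funct. Anal. Appl.} 3 (1969), 335--336.

\bibitem{N} S. Newhouse, Continuity properties of entropy, \textit{Ann. of Math.} 129 (1989), 215--235.

\bibitem{O} E. R. Oliveira, Generic properties of Lagrangians on surfaces: the Kupka-Smale theorem, \textit{Discrete Contin. Dyn. Syst.} 21 (2008), 551--569.

\bibitem{RR} L. Rifford, R. Ruggiero, Generic properties of closed orbits of Hamiltonian flows from Ma\~n\'e's viewpoint, \textit{Int. Math. Res. Not.} (2012), 5246--5265.

\bibitem{Y85} Y. Yomdin, A quantitative version of the Kupka-Smale theorem, \textit{Ergodic Theory Dynam. Systems} 5 (1985), 449--472.

\bibitem{Y87} Y. Yomdin, Volume growth and entropy, \textit{Israel J. Math.} 57 (1987), 285--300.

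\end{thebibliography}

\end{document}
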